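\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathbb F}\newcommand{\E}{\mathbb E}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}\newcommand{\im}{\operatorname{Im}}
\newcommand{\Pf}{\operatorname{Pf}}\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}\newcommand{\cQ}{\mathcal Q}\newcommand{\cO}{\mathcal O}
\newcommand{\bpsi}{\bar\psi}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{defn}{Definition}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Spectral moments with general entries]{Spectral moments of real, complex and symplectic\\ non-Hermitian random matrices with general entries:\\ expansion to all orders}
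\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N\times N$ real, complex and quaternion random matrices with independent entries, and more generally elliptic random matrices. We prove that the expectation of every $k$-point eigenvalue statistic agrees, up to an arbitrary negative power of $N$, with its expectation in the corresponding Gaussian ensemble reweighted by a polynomial of bounded degree in traces. The entries need no density, and only their covariance has to match the Gaussian one. The result holds on all polynomial scales, in the bulk, at the edge and on the real axis. As a consequence, the mixed spectral moments have complete expansions in powers of $N^{-1/2}$ in all three symmetry classes. So does the expected number of real eigenvalues of a real matrix, for instance one with independent random signs.
\end{abstract}

\maketitle

\section{Introduction}

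The moment method is the oldest tool of random matrix theory, and it is exact. For a Hermitian matrix with independent entries, a power sum of the eigenvalues is a polynomial in the entries. Its expectation is therefore a finite sum of powers of $N$, whatever the entry distribution. In the Gaussian case this is the genus expansion of Harer and Zagier \cite{HZ}.

A distribution in the complex plane is determined by its \emph{mixed} moments, and $\sum_j z_j^{p_1}\bar z_j^{p_2}$ is not a polynomial in the entries of a non-Hermitian matrix. For Gaussian matrices, integrability makes up for this. Akemann, Byun and Oh \cite{ABO} evaluated the mixed moments of the complex and symplectic elliptic Ginibre ensembles through planar (skew-)orthogonal polynomials, and obtained genus-type expansions. Moments of the real Ginibre ensemble are studied in \cite{FR,BF}. Its expected number of real eigenvalues was expanded to all orders by Edelman, Kostlan and Shub \cite{EKS}; see \cite{FN08,BKLL} for the elliptic case.

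For non-Gaussian entries, the leading term is given by the circular and elliptic laws \cite{TV10,NO}. Cipolloni, Erd\H{o}s and Schr\"oder \cite{CES1,CES2} found the term of order one in smooth linear statistics of i.i.d.\ matrices. Local statistics were shown to be universal under a four moment condition by Tao and Vu \cite{TV15}, and later without it \cite{CES3,MO,Os,DY}. For recent work on counting statistics, see \cite{CEK}. These arguments pass through Girko's Hermitisation, where the smallest singular values limit the precision. To our knowledge, no complete expansion of a mixed moment has appeared for a general entry distribution.

In this work we obtain such expansions in all three symmetry classes. They follow from a general principle: to any polynomial accuracy, the moment method applies to all $k$-point eigenvalue statistics of non-Hermitian matrices.

\medskip

We now define the models. Let $\F\in\{\R,\C,\HH\}$, let $\beta=\dim_\R\F$, and fix $\tau\in[0,1)$. The elliptic Ginibre matrix $G$ is the $N\times N$ matrix over $\F$ with density proportional to
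\[
\exp\Big(-\frac{\beta}{2(1-\tau^2)}\re\Tr(GG^*-\tau G^2)\Big).
\]

\begin{defn}
An $N\times N$ matrix $X=(x_{ij})$ over $\F$ is \emph{admissible} if the pairs $(x_{ij},x_{ji})$, $i<j$, and the entries $x_{ii}$ are independent, with the laws of a fixed pair $(x,y)$ and a fixed variable $x_0$ respectively, and the following hold.
\begin{itemize}
\item[(A1)] $x,y,x_0$ are centred with all moments finite, and $(x,y)$ has the same law as $(y,x)$.
\item[(A2)] $\beta\,\E[\re(xa+yb)]^2=|a|^2+|b|^2+2\tau\re(ab)$ for all $a,b\in\F$.
\item[(A3)] With $\chi(a):=\sup_{b\in\F}|\E e^{\ii\beta\re(xa+yb)}|$ and $g$ a standard Gaussian in $\F$, we have $\limsup_{t\to\infty}\E\chi(tg)<1$.
\end{itemize}
\end{defn}

Condition (A2) says that the off-diagonal entries have the covariance of $G$. Condition (A3) holds in each of the following cases.
\begin{itemize}
\item \textbf{Independent entries.} If $x,y$ are independent, then $\E\chi(tg)^2=\E e^{-\beta t^2|x-y|^2/2}\to\mathbb P(x=y)<1$. In particular, every real i.i.d.\ matrix with mean $0$, variance $1$ and all moments finite is admissible.
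\item \textbf{Correlated signs.} If $x,y$ are uniform signs with correlation $\tau$, then $\chi(a)\le\tau+(1-\tau)|\cos a|$.
\item \textbf{Non-singular laws.} If the law of $(x,y)$ has an absolutely continuous component, (A3) follows from the Riemann--Lebesgue lemma.
\end{itemize}

Let $z_1,\dots,z_{N'}$ be the eigenvalues of $X/\sqrt N$. Here $N'=N$ for $\F=\R,\C$. For $\F=\HH$ we take the $N'=2N$ eigenvalues of the complex representation.

\begin{defn}
For $F:\C^k\to\C$ and $p_1,p_2\in\mathbb Z_{\ge0}$, let
\[
S_F(X):=\sum_{j_1,\dots,j_k\text{ distinct}}F(z_{j_1},\dots,z_{j_k}),\qquad
M^{\F}_{p_1,p_2,N}(X):=\frac N{N'}\,\E\sum_j z_j^{p_1}\bar z_j^{p_2}.
\]
We write $\|F\|$ for the sum of the supremum and the Lipschitz constant of $F$. When $\F=\R$, the latter refers to the metric $|z-w|+|\mathbf 1_\R(z)-\mathbf 1_\R(w)|$, so that $F$ may treat real and non-real eigenvalues separately.
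\end{defn}

For $X=G$ and $\F=\C,\HH$, these are the moments studied in \cite{ABO}, up to scaling.

\section{Main results}

Our results are of two kinds.
\begin{itemize}
\item Theorem~\ref{thm:main} expresses the eigenvalue statistics of $X$, to all orders, as Gaussian expectations.
\item Theorem~\ref{thm:moments} gives the resulting complete expansions of spectral moments.
\end{itemize}

\subsection{Expansion of eigenvalue statistics}

Let $L_M$ be the unique polynomial of degree at most $M$ in the real components of the entries such that
\begin{equation}\label{LM}
\E[P(G)L_M(G)]=\E P(X)\quad\text{for all polynomials $P$ of degree at most $M$.}
\end{equation}
This is a truncated Edgeworth (Gram--Charlier) series, known in statistics as the low-degree likelihood ratio \cite{KWB}. Let $\overline L_M$ be its average under conjugation by the unitary group $U_N(\F)$. Since $S_F$ is invariant, $\E[S_F(G)L_M(G)]=\E[S_F(G)\overline L_M(G)]$.

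\begin{thm}[\textbf{Expansion around the Gaussian ensemble}]\label{thm:main}
For all $k\ge1$ and $D>0$ there is $M_0=M_0(\F,\tau,k,D)$ with the following property. If $X$ is admissible and $M\ge M_0$, then
\begin{equation}\label{main}
\big|\E S_F(X)-\E[S_F(G)\,\overline L_M(G)]\big|\le C\|F\|N^{-D}
\end{equation}
for all $N$ and all $F:\C^k\to\C$, with $C$ independent of $N$ and $F$. Moreover, $\sup_N\E\,\overline L_M(G)^2<\infty$. For large $N$, the weight $\overline L_M$ is a polynomial in traces of words in $G,G^*$, with coefficients rational in $N$.
\end{thm}

The function $F$ may depend on $N$, and $D$ is arbitrary. Thus \eqref{main} covers global and local statistics alike, down to scales far below the eigenvalue spacing. By \eqref{LM}, the Gaussian term equals $\E(\Pi_MS_F)(X)$, where $\Pi_M$ is the orthogonal projection of $L^2(G)$ onto polynomials of degree at most $M$. So $S_F$ can be replaced in expectation by a trace polynomial that does not depend on the entry distribution.

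\begin{cor}\label{cor}
Let $X$ and $X_1$ be admissible, with the same $\F$ and $\tau$.
\begin{itemize}
\item[\textup{(i)}] If their entries have the same joint moments up to order $M_0$, then $|\E S_F(X)-\E S_F(X_1)|\le C\|F\|N^{-D}$.
\item[\textup{(ii)}] For $f:\C\to\C$ and each integer $p\ge1$,
\[
\E|S_f(X)-\E S_f(G)|^{2p}\le C\big(\E|S_f(G)-\E S_f(G)|^{4p}\big)^{1/2}+C\|f\|^{2p}N^{-D}.
\]
\end{itemize}
\end{cor}

Part (i) is immediate, and extends the four moment theorem of \cite{TV15} to arbitrary accuracy. For (ii), expand the power into statistics $S_F$, apply \eqref{main}, and use the Cauchy--Schwarz inequality.

\subsection{Spectral moments and real eigenvalues}

\begin{thm}[\textbf{Complete expansion of spectral moments}]\label{thm:moments}
Let $X$ be admissible. For every $J\ge1$ we have the following, as $N\to\infty$.
\begin{itemize}
\item[\textup{(i)}] For $\F=\R,\C,\HH$ and all $p_1,p_2$,
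\[
M^\F_{p_1,p_2,N}(X)=\sum_{j=0}^{J-1}c_jN^{1-j/2}+O(N^{1-J/2}),
\]
where $c_0$ is the $(p_1,p_2)$ moment of the uniform law on the ellipse with semi-axes $1\pm\tau$.
\item[\textup{(ii)}] For $\F=\R$, each moment $\E\sum_{z_j\in\R}z_j^p$ of the real eigenvalues has a complete expansion in powers of $N^{-1/2}$. In particular,
\[
\E\,\#\{j:z_j\in\R\}=\sqrt{\frac{2(1+\tau)N}{\pi(1-\tau)}}+\sum_{j=0}^{J-1}a_jN^{-j/2}+O(N^{-J/2}).
\]
\end{itemize}
Each coefficient is a polynomial in finitely many moments of $(x,y)$ and $x_0$.
\end{thm}

\begin{ex}
For independent uniform $\pm1$ entries, the expected number of real eigenvalues is $\sqrt{2N/\pi}+a_0+a_1N^{-1/2}+\cdots$ to all orders. Neither the lattice structure of the entries nor the parity of $N$ produces an oscillating term of polynomial size.
\end{ex}

\begin{rem}
The proof reduces each coefficient to finitely many explicit Gaussian integrals. We do not give closed forms for them, and our $M_0$ is not optimal. The estimates are not uniform as $\tau\uparrow1$.
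\end{rem}

\begin{rem}
We use neither Hermitisation nor local laws. The starting point is a Kac--Rice formula for invariant subspaces. It is a form of the partial Schur decomposition of \cite{EKS}, which Maltsev and Osman \cite{MO} combined with Grassmann integration for matrices with a Gaussian component. Grassmann integrals for characteristic polynomials with general entries appear in \cite{Af}. Three further steps give Theorem~\ref{thm:main}.
\begin{itemize}
\item We attach a random vector to each real eigenvalue. This turns the absolute value in the Jacobian into a square, and is a probabilistic form of the familiar device $|\det|=\det^2/|\det|$, cf.\ \cite{Fy}.
\item For typical subspaces, we multiply the non-Gaussian cumulants by powers of a complex parameter. A supersymmetric cancellation keeps the integral polynomially bounded on a disc of radius $N^\eps$, and Cauchy's estimate gives the expansion.
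\item The total number of $k$-tuples of eigenvalues is deterministic, and the expansion shows that the typical subspaces already account for it. Hence atypical subspaces of $X$ never have to be estimated directly.
\end{itemize}
\end{rem}

\subsection*{Plan of the paper}
Section~\ref{sec:pre} contains notation and three lemmas. In Section~\ref{sec:proofs} we deduce Theorem~\ref{thm:main} from an estimate for one integral, prove that estimate, and then prove Theorem~\ref{thm:moments}.

\section{Preliminaries}\label{sec:pre}

Throughout, $N$ is large. Constants $C$ in powers of $N$ depend only on $\F,\tau,k$, unless indicated by a subscript. \emph{Overwhelming probability} means probability $1-O(N^{-D})$ for every $D$.

To treat the three classes together, we replace each element of $\F$ by its real $\beta\times\beta$ matrix of left multiplication. The adjoint then becomes the transpose $^t$, and the trace $\tr$ of the real matrix is $\beta\re\Tr$. We also allow linear combinations of such matrices with complex or Grassmann coefficients. The symbol $\ii$ denotes the new scalar imaginary unit, $^t$ remains linear, $^\dagger$ is the Hermitian adjoint, and $\|Y\|^2=\tr YY^\dagger$. A \emph{standard Gaussian} matrix over $\F$ has density proportional to $e^{-\|Y\|^2/2}$. In this notation,
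\begin{equation}\label{q}
\E e^{\tr G\Xi}=e^{q(\Xi)/2},\qquad q(\Xi):=\tr\Xi\Xi^t+\tau\tr\Xi^2 .
\end{equation}

\subsection{The Edgeworth weight}

An \emph{edge} is a set $e=\{i,j\}\subset\{1,\dots,N\}$; it is a \emph{loop} if $i=j$. Put $\xi_e=(\Xi_{ij},\Xi_{ji})$. As formal power series,
\[
\E e^{\tr X\Xi}=\prod_e\varphi_e(\xi_e),\qquad e^{q(\Xi)/2}=\prod_e\gamma_e(\xi_e),\qquad R_e:=\varphi_e/\gamma_e .
\]
By (A1) and (A2), $R_e-1$ starts in degree $3$, or in degree $2$ for a loop. Let $R^{(p)}$ be the part of degree $p$ of $\prod_eR_e$. The generating function of the Hermite polynomials gives $L_M=\sum_{p\le M}L^{(p)}$, where $L^{(p)}$ lies in the $p$-th Wiener chaos and
\begin{equation}\label{chaos}
\E[L^{(p)}(G)e^{\tr G\Xi}]=e^{q(\Xi)/2}R^{(p)}(\Xi).
\end{equation}

\begin{lem}\label{lem:weight}
The weight $\overline L_M$ has the properties stated in Theorem~\ref{thm:main}. Its coefficients are polynomials in the moments of the entries.
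\end{lem}

\begin{proof}
The map $R^{(p)}\mapsto L^{(p)}$ commutes with conjugation. It is bounded, uniformly in $N$, from tensors with the Euclidean norm to $L^2$.

Consider a monomial $\mu$ of $R^{(p)}$ with $v$ distinct matrix indices. Averaging over $O\in U_N(\F)$ is an orthogonal projection, so the average of $\mu$ has squared norm
\[
\E\langle\mu,O\cdot\mu\rangle\le C_p\E|O_{11}|^{2p}\le C_pN^{-p}.
\]
Conjugation by diagonal sign matrices shows that the average vanishes unless every index occurs an even number of times. Every index occurs at least three times, hence at least four times, and so $v\le p/2$. There are $O(N^v)$ monomials with $v$ indices, with bounded coefficients. This proves the $L^2$ bound.

By permutation invariance, $\overline L_M$ is a finite sum of terms $N(N-1)\cdots(N-v+1)$ times the average of a fixed polynomial in finitely many entries. By the Weingarten formula \cite{CS}, such an average is a trace polynomial with coefficients rational in $N$.
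\end{proof}

\subsection{A cluster expansion}\label{sec:cluster}

Attach to each site $i\le N$ a fixed number of Grassmann generators and a commuting variable $s_i$ with $s_i^2=1$. On the resulting algebra we use the submultiplicative norm
\[
\Big\|\sum_\mu c_\mu\mu\Big\|_*:=\sum_\mu|c_\mu|\,L^{|\operatorname{supp}\mu|}.
\]
Here $\operatorname{supp}\mu$ is the set of sites in the monomial $\mu$, and $L\ge4$ is a constant. Let $\langle\cdot\rangle$ be the uniform average over the signs, combined with a product over sites of normalised even functionals on the Grassmann algebras. Assume that $|\langle\mu\rangle|\le(L/4)^{|\operatorname{supp}\mu|}$.

\begin{lem}\label{lem:cluster}
Let $1\le\rho\le N^{1/20}$, and let $f_e$ be even elements supported in $e$. For loops, assume $\|f_e\|_*\le\rho/N$. For other edges, assume $f_e=f_e^++s_is_jf_e^-$ with $f_e^\pm$ free of signs, $\|f_e\|_*\le\rho N^{-3/2}$ and $\|f_e^+\|_*\le\rho N^{-2}$. Then for every element $\cO$,
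\[
\Big|\Big\langle\cO\prod_e(1+f_e)\Big\rangle\Big|\le C\|\cO\|_*\exp\Big|\sum_e\langle f_e\rangle\Big|.
\]
\end{lem}

\begin{proof}
We use the usual induction for polymer models, cf.\ \cite{Do}. For a set $\Gamma$ of edges, let $f_\Gamma=\prod_{e\in\Gamma}f_e$ and let $v(\Gamma)$ be its vertex set. Put $\eta=2\rho N^{-1/2}\ge\sum_{e\ni i}\|f_e\|_*$.

A connected $\Gamma$ with $p$ edges is the image of one of at most $4^p$ rooted plane trees. Hence the sum of $\prod_{e\in\Gamma}\|f_e\|_*$ over such $\Gamma$ through a given site is at most $(4\eta)^p$. If an endpoint of a non-loop $e$ lies in no other edge of $\Gamma$, only $f_e^+$ contributes to $\langle f_\Gamma\rangle$. Using this for $p=1,2$, and summing over connected $\Gamma$, we get
\[
\eta':=\max_i\sum_{v(\Gamma)\ni i}4^{|v(\Gamma)|}|\langle f_\Gamma\rangle|\le C\rho^2/N,
\qquad\sum_{|\Gamma|\ge2}|\langle f_\Gamma\rangle|\le C\rho^3N^{-1/2}.
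\]
For a set $I$ of sites let $Z(I)=\langle\prod_{e\subset I}(1+f_e)\rangle$. Then
\[
Z(I)=Z(I\setminus i)+\sum_{\Gamma\text{ connected},\ i\in v(\Gamma)\subset I}\langle f_\Gamma\rangle\,Z(I\setminus v(\Gamma)).
\]
Induction on $|I|$ gives $|Z(I)/Z(I\setminus i)-1|\le\eta'$. Substituting this back, the logarithm of the ratio is $\sum_\Gamma\langle f_\Gamma\rangle+O(\eta'^2)$. Adding the sites one at a time, we find $\log Z=\sum_e\langle f_e\rangle+o(1)$ for $Z=Z(\{1,\dots,N\})$.

Finally, let $\cO=\mu$ be a monomial. Expand the product and separate the components that meet $\operatorname{supp}\mu$. Removing a site changes $|Z(I)|$ by a factor at most $2$. The left-hand side is therefore at most
\[
|Z|\Big[\frac L4\cdot2\sum_{p\ge0}(16\eta)^p\Big]^{|\operatorname{supp}\mu|}\le|Z|\,\|\mu\|_*.\qedhere
\]
\end{proof}

\subsection{Real eigenvalues of the Gaussian ensemble}

Let $p_l$ be the planar Hermite polynomials, defined by $p_0=1$ and $\zeta p_l=p_{l+1}+l\tau p_{l-1}$. For the real elliptic Ginibre matrix $G_n$ of size $n$, it was shown in \cite{APS} that
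\[
\E|\det(G_n-\zeta)|^2=n!\sum_{0\le l\le s\le n}\tau^{s-l}\frac{|p_l(\zeta)|^2}{l!}.
\]
By Mehler's formula, for $|t|<1$,
\begin{equation}\label{mehler}
\sum_{n\ge0}\frac{t^n}{n!}\E|\det(G_n-\zeta)|^2
=\frac{(1-\tau^2t^2)^{-1/2}}{(1-t)(1-\tau t)}
\exp\Big(\frac{t(\re\zeta)^2}{1+\tau t}+\frac{t(\im\zeta)^2}{1-\tau t}\Big).
\end{equation}

\begin{lem}\label{lem:real}
Let $\F=\R$, $K>0$ and $\ell=\sqrt{K\log N/N}$. With probability at least $1-N^{C-K/2}$, every real eigenvalue $\lambda$ of $G/\sqrt N$ satisfies
\[
|\lambda|\le(1+\tau)(1+\ell),\qquad\|(G'-\sqrt N\lambda)^{-1}\|\le N^{K-2},
\]
where $G'$ is the compression of $G$ to the orthogonal complement of the eigenvector.
\end{lem}

\begin{proof}
By the Schur decomposition \cite{EKS}, which is the case $d=1$ of \eqref{KR} below,
\[
\E\sum_\lambda\Psi(\lambda,G')\le N^C(e/N)^{N/2}\int e^{-\frac{N\lambda^2}{2(1+\tau)}}\,
\E\big[|\det(G_{N-1}-\sqrt N\lambda)|\,\Psi(\lambda,G_{N-1})\big]\,d\lambda
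\]
for invariant $\Psi\ge0$. Put $w=\lambda/(1+\tau)$. Apply the Cauchy--Schwarz inequality, and bound the second moment by \eqref{mehler} at $t=\min(w^{-2},1-1/N)$. This gives the bound
\[
N^C\int e^{-N(|w|-1)_+^2/2}(\E\Psi^2)^{1/2}\,d\lambda .
\]
The first claim follows. For the second, $G_{N-1}$ is the sum of $\sqrt{1-\tau}$ times a standard Gaussian matrix and an independent matrix. By \cite{SST}, $\mathbb P(\|(G_{N-1}-\sqrt N\lambda)^{-1}\|>u)\le N^C/u$.
\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:main}}

We use a small constant $\eps=\eps(\F,\tau,k)>0$ and large constants $K$, $M$, $B$, chosen in this order.

\subsubsection*{Regularisation}
Let $\widetilde X$ be obtained from $X$ by setting to zero each pair, or diagonal entry, that contains an entry of modulus above $N^\eps$. Then $\widetilde X=X$ with overwhelming probability, and each moment of the entries changes by less than any power of $N$. Put
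\[
\widehat X=s(\widetilde X+\sigma G_0)s,\qquad\sigma=N^{-B},
\]
where $G_0$ is standard Gaussian, $s$ is a diagonal matrix of uniform signs, and all are independent. Let $\widehat L_M$ be the polynomial \eqref{LM} for $\widehat X$. It differs from the sign average of $L_M$ by $O(N^{2M-2B})$ in $L^2$.

\subsubsection*{Marked invariant subspaces}
For now let $X$ denote either $\widehat X$ or $G$. Its spectrum is almost surely simple. Each $k$-tuple of eigenvalues belongs to a smallest invariant $\F$-subspace, of dimension $d\le2k$. For an invariant subspace, choose a uniformly random orthonormal frame $V_1$ and write $XV_1=\sqrt NV_1T_1$. Then
\begin{equation}\label{subspaces}
S_F(X)=\sum_{d\le2k}\ \sum_{\text{invariant subspaces of dimension }d}F_d(T_1),
\end{equation}
where $F_d(T_1)$ is the sum of $F$ over the tuples for which this subspace is the smallest one.

Let $\Pi=1-V_1V_1^t$, and let $X'$ be the compression of $X$ to the range of $\Pi$. If $\F=\R$, let $\Lambda_2=\operatorname{diag}(\lambda_1<\dots<\lambda_{d'})$ list the real eigenvalues of $T_1$. Otherwise put $d'=0$. Take an independent standard Gaussian $N\times d'$ matrix $g$, and solve
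\begin{equation}\label{attach}
X'Y-\sqrt N\,Y\Lambda_2=-\Pi g,\qquad Y=\Pi Y .
\end{equation}
Write $Y=V_2r^{-1}$, where $V_2$ is a uniformly random orthonormal frame of the range of $Y$. Put $n=d+d'$, $m=\beta n$ and $V=\sqrt N(V_1,V_2)$. Then $V^tV=N$, and for a unique $T_{12}$,
\begin{equation}\label{constraint}
\frac{XV}{\sqrt N}+(0,gr)=VT,\qquad
T=\begin{pmatrix}T_1&T_{12}\\0&r^{-1}\Lambda_2r\end{pmatrix}.
\end{equation}
We call $(V,T,r)$ the \emph{mark} of the subspace. Let $h=1-\chi^2$. A mark is \emph{good} if it satisfies the following two conditions.
\begin{itemize}
\item[(G1)] The rows $v_i$ of $V$ satisfy $\|v_i\|\le N^\eps$. Their empirical moments of degree at most $4$ are within $N^{-1/4}$ of the standard Gaussian ones. For all rows $u\in\F^n$ with $\|u\|\le N^{B+1}$,
\begin{equation}\label{unstructured}
\sum_jh(v_ju^t/\sqrt N)\ge c_*\min(\|u\|^2,N).
\end{equation}
\item[(G2)] $\|T\|,\|r\|\le C_*$, $\|r^{-1}\|\le N^K$, and $|\lambda_l|\le(1+\tau)(1+\ell)$ for $l\le d'$.
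\end{itemize}

\begin{lem}\label{lem:good}
There are $c_*,C_*>0$, independent of $\eps,K,B$, such that for $X=G$ all marks satisfy \textup{(G1)} with overwhelming probability, and all satisfy \textup{(G2)} with probability at least $1-N^{C-K/2}$.
\end{lem}

\begin{proof}
There are at most $N^C$ subspaces. If they are labelled by their eigenvalues, each $V/\sqrt N$ is Haar distributed. So we may write $V=\Gamma(\Gamma^t\Gamma/N)^{-1/2}$ with $\Gamma$ standard Gaussian, and the first two parts of (G1) are standard.

The function $h$ is Lipschitz. It satisfies $h(la)\le l^2h(a)$ for integers $l$, since $1-\cos l\vartheta\le l^2(1-\cos\vartheta)$. By (A3), the Gaussian mean of $h(t\,\cdot)$ is therefore bounded below for $t\ge1/4$. Hoeffding's inequality and a net of polynomial size give \eqref{unstructured} for $\Gamma$ and $\sqrt N/2\le\|u\|\le2N^{B+1}$. This transfers to $V$ by a linear change of $u$, and to smaller $u$ by $h(la)\le l^2h(a)$.

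With overwhelming probability, $G$ and $g$ have operator norm $O(\sqrt N)$. Given such a $G$, the columns of $Y$ are independent Gaussian vectors with covariance at least $c\Pi/N$. Each has distance at least $c$ from the span of the others, except with probability $e^{-cN}$. Hence $\|r\|\le C_*$, and \eqref{constraint} bounds $T$. The rest follows from Lemma~\ref{lem:real}, because $(X'-\sqrt N\lambda_l)^{-1}$ is a diagonal block of the block triangular matrix $(G'-\sqrt N\lambda_l)^{-1}$.
\end{proof}

\subsubsection*{The Kac--Rice formula}
Let $\Lambda$ be a normal $n\times n$ matrix over $\F$ with the same eigenvalues as $T$. For any matrix $X$, define the real determinant
\begin{equation}\label{j}
j(X):=\det\big(Y\mapsto X'Y/\sqrt N-Y\Lambda\big)\quad\text{on }\{Y\in\F^{N\times n}:Y=\Pi Y\}.
\end{equation}
Let $I_X(V,T,r)$ be $(2\pi e/\beta)^{mN/2}$ times the density, at the point $VT$, of the measure
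\[
\E\big[j(X);\ XV/\sqrt N+(0,gr)\in\cdot\ \big].
\]
Let $S_F^{\rm good}$ be the sum \eqref{subspaces} restricted to good marks.

\begin{lem}\label{lem:KR}
There are constants $0<c_{d,d'}\le N^C$, independent of the law of $X$, such that
\[
\E S_F^{\rm good}(X)=\sum_{d,d'}c_{d,d'}\int_{\rm good}F_d(T_1)\,I_X(V,T,r)\,dV\,dT_1\,dT_{12}\,\frac{dr}{|\det r|^{d'}} .
\]
Here $dV$ is Haar probability measure, and for $\F=\R$ the matrix $T_1$ is restricted to have $d'$ real eigenvalues.
\end{lem}

\begin{proof}
Invariant subspaces are the zeros of the section $V_1\mapsto\Pi XV_1$ over the Grassmannian. Its derivative at a zero is $\mathcal S:Y\mapsto X'Y-\sqrt NYT_1$. If $p_X$ is the density of $X$, the area formula gives
\begin{equation}\label{KR}
\E\sum\Psi=\operatorname{vol}(\mathrm{Gr}_\F(N,d))\,N^{\beta d^2/2}\int dV_1\,dT_1\int_{XV_1=\sqrt NV_1T_1}\Psi\,|\det\mathcal S|\,p_X\,dX .
\end{equation}
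The volume is a ratio of products of sphere areas, and is at most $N^C(2\pi e/\beta N)^{\beta Nd/2}$. For $\F=\C,\HH$, the matrix $T_1$ is similar to a complex one. So $\mathcal S$ is similar to a complex linear map, $\det\mathcal S\ge0$, and we are done.

For $\F=\R$, change variables from $g$ to $(V_2,r,T_{12})$. There are four factors.
\begin{itemize}
\item The map $Y\mapsto\Pi g$ has Jacobian $\prod_l|\det(X'-\sqrt N\lambda_l)|$.
\item In polar coordinates, $dY=\operatorname{vol}(\mathrm{Gr}_\R(N-d,d'))\,|\det r|^{-(N-d)}\,dV_2\,dr/|\det r|^{d'}$.
\item The map $T_{12}\mapsto V_1^tg$ has Jacobian $N^{dd'/2}|\det r|^{-d}$.
\item The density of $g$ is $|\det r|^N$ times that of $gr$.
\end{itemize}
The powers of $\det r$ reduce to $|\det r|^{-d'}$. Each real eigenvalue now occurs twice and the others occur in conjugate pairs. Hence $|\det\mathcal S|\prod_l|\det(X'-\sqrt N\lambda_l)|=N^{m(N-d)/2}j(X)$.
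\end{proof}

By linearity, the lemma also holds for the signed density $\widehat L_Mp_G$. We denote the corresponding integrand by $I_M$.

Let $\psi$ and $\bpsi$ be $N\times n$ and $n\times N$ matrices over $\F$ whose real components are independent Grassmann generators. Row $i$ of $\psi$ and column $i$ of $\bpsi$ belong to site $i$. Normalise the Berezin integral so that $\int e^{-\tr\bpsi\psi}\,d\theta=1$. Then
\begin{equation}\label{berezin}
j(X)=\int\cO\,\exp\big(\tr(X\psi\bpsi)/\sqrt N+\tr\Lambda\bpsi\psi\big)\,d\theta,\qquad\|\cO\|_*\le N^C,
\end{equation}
where $\cO$ is a constant times the product of the components of $V_1^t\psi$ and $\bpsi V_1$. The following estimate is proved in Subsection~\ref{sec:key}.

\begin{prop}\label{prop:key}
There is $C_0=C_0(\F,\tau,k,K)$ such that, for all fixed $M$ and $B\ge5$, and uniformly over good marks,
\[
|I_{\widehat X}|\le N^{C_0},\qquad|I_{\widehat X}-I_M|\le N^{C_0-\eps M}.
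\]
The same holds for any $j$ of the form \eqref{berezin}.
\end{prop}

The domain of integration in Lemma~\ref{lem:KR} has volume at most $N^{C_K}$. We enlarge $C_0$ to absorb this volume and $c_{d,d'}$.

\subsubsection*{Counting}
Let $|F|\le1$ be measurable. Lemma~\ref{lem:KR} and Proposition~\ref{prop:key} give
\[
\E S_F^{\rm good}(\widehat X)=\E[\widehat L_M(G)S_F^{\rm good}(G)]+O(N^{C_0-\eps M}).
\]
On the right, replace $\widehat L_M$ by the sign average of $L_M$, and add back the bad marks. The contribution of marks violating (G2), averaged over the auxiliary randomness, is an invariant function of $G$. For it we may use the weight $\overline L_M$, so it is $O(N^{C-K/4})$ by Lemmas~\ref{lem:weight} and~\ref{lem:good}. The remaining bad marks violate (G1), and are negligible because $\|L_M\|_{L^2}\le N^{C_M}$. Choosing $K$, then $M$, then $B$ large, we obtain
\begin{equation}\label{goodpart}
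\E S_F^{\rm good}(\widehat X)=\E[\overline L_M(G)S_F(G)]+O(N^{-D}).
\end{equation}

Now take $F=1$. The sum $S_1=N'(N'-1)\cdots(N'-k+1)$ is deterministic, and $\E\overline L_M=1$. Hence \eqref{goodpart} says that
\begin{equation}\label{mass}
\E\big[S_1-S_1^{\rm good}(\widehat X)\big]=O(N^{-D}).
\end{equation}
Since $|S_F-S_F^{\rm good}|\le S_1-S_1^{\rm good}$, the estimate \eqref{main} holds for $\widehat X$.

\subsubsection*{Removing the regularisation}
Apply \eqref{mass} to single eigenvalues, with $D+k$ in place of $D$. Except with probability $O(N^{-D-k})$, the smallest invariant subspace of each eigenvalue $z$ of $\widehat X/\sqrt N$ has a good mark.

For such a subspace, $j(X)=|\det(X'/\sqrt N-z)|^2$, in the complex representation if $\F=\HH$. Multiplying by the squared Hilbert--Schmidt norm of $(X'/\sqrt N-z)^{-1}$ gives the sum of the squared moduli of the cofactors. This is again of the form \eqref{berezin}, since each term requires four more linear forms in $\cO$. The first bound of Proposition~\ref{prop:key} therefore gives
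\[
\E\sum_{\rm good}\|(X'/\sqrt N-z)^{-1}\|^2\le CN^{C_0},\qquad
\E\,\#\{\text{good }z:0<|\im z|<\eta\}\le C\eta N^{C_0}.
\]
Take $\eta=N^{-C_0-D-k}$, which does not depend on $B$. Except with probability $O(N^{-D-k})$, all these inverses have norm at most $1/(2\eta)$, and no eigenvalue has $0<|\im z|<\eta$. The open discs of radius $\eta$ about the eigenvalues are then disjoint. By the block triangular form, the resolvent of $\widehat X/\sqrt N$ is at most $N^C\eta^{-3}$ on their boundaries.

For $B$ large, each disc thus still contains exactly one eigenvalue when $\sigma G_0$ is removed. If $\F=\R$, this eigenvalue is real exactly when the centre is. Hence $\E|S_F(X)-S_F(\widehat X)|\le C\|F\|N^{-D}$. Together with Lemma~\ref{lem:weight}, this proves the theorem. \qed

\subsection{Proof of Proposition~\ref{prop:key}}\label{sec:key}

\subsubsection*{Step 1: Fourier inversion}
Put $H=0\oplus r^tr$ and $\Theta=(1+H)^{-1/2}$. Define $W$ by $W+\tau W^t=\Lambda$, and let
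\[
b:=\max_{Z\in\F^{n\times n}}\big[\tr ZT-\tfrac12q(Z)-\tfrac12\tr Z^tHZ\big],\qquad
\Phi:=b+\tfrac12\log\det(1+H)-\tfrac12q(W).
\]
The maximum is attained at $Z=S^t$, where $S+\tau S^t+SH=T$. For $U\in\F^{N\times n}$ with rows $u_i$, set
\[
P=S^tV^t+\ii\,\Theta U^t,\qquad\Xi=(VP+\psi\bpsi)/\sqrt N .
\]
Normalise $dU$ so that $e^{-\|U\|^2/2}dU$ is a probability measure. The measure defining $I_{\widehat X}$, tilted by $e^{\tr S^tV^t\cdot}$, has a Schwartz density. Fourier inversion gives
\begin{equation}\label{fourier}
I_{\widehat X}=\frac{e^{mN/2}}{\det(1+H)^{N/2}}\int dU\,e^{-\tr PVT+\frac12\tr P^tHP}\int d\theta\;\cO\,e^{\tr\Lambda\bpsi\psi}\;\E e^{\tr\widehat X\Xi}.
\end{equation}
Write $\E e^{\tr\widehat X\Xi}=e^{q(\Xi)/2}\,\E_s\prod_eR_e(s_is_j\xi_e)$, where the entire functions $R_e$ now refer to $\widetilde X+\sigma G_0$.

By the equation for $S$, the terms of the exponent without Grassmann variables add up to $-Nb-\mathcal E(U)$, where
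\begin{equation}\label{EU}
2\mathcal E(U)=\|U\|^2+\frac\tau N\tr(\Theta U^tV)^2\ge\|U\|^2-\frac\tau N\|V^tU\|^2 .
\end{equation}
Since $\tau<1$ and $V$ has bounded rank, the density of $e^{-\mathcal E(U)}dU$ with respect to the standard Gaussian law is bounded in some $L^p$, $p>1$. We use this below through H\"older's inequality.

The cross term of $q(\Xi)/2$ is $-N^{-1}[\tr(\bpsi P^t\,V^t\psi)+\tau\tr(\bpsi V\,P\psi)]$. It is a sum of boundedly many products of two odd linear forms, so its exponential is a polynomial of bounded degree. The product $\cO_U$ of this exponential with $\cO$ satisfies $\|\cO_U\|_*\le(N(1+\|U\|))^C$. We arrive at
\begin{equation}\label{rep}
I_{\widehat X}=e^{-N\Phi}\int dU\,e^{-\mathcal E(U)}\,\mathcal F\Big(\cO_U\prod_eR_e(s_is_j\xi_e)\Big),
\end{equation}
where
\[
\mathcal F(\cO'):=e^{N(m-q(W))/2}\,\E_s\int d\theta\;\cO'\,e^{\tr\Lambda\bpsi\psi+q(\psi\bpsi)/2N}.
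\]

\subsubsection*{Step 2: Decoupling the sites}
We have $q(\psi\bpsi)=\tr(\psi^t\psi\,\bpsi\bpsi^t)-\tau\tr(\bpsi\psi)^2$. Let $Q=-Q^t$ and $A=A^\dagger$ range over $\F^{n\times n}\otimes_\R\C$, with Gaussian density proportional to $e^{-N(\|Q\|^2+\|A\|^2)/2}$. Then
\[
e^{q(\psi\bpsi)/2N}=\E\exp\big(\tfrac12\tr Q\psi^t\psi+\tfrac12\tr Q^\dagger\bpsi\bpsi^t+\ii\sqrt\tau\tr A\bpsi\psi\big).
\]
Shift the contour by $A\to A+\ii\sqrt\tau W^t$. With $\theta=(\psi,\bpsi^t)$, this gives
\[
\mathcal F(\cO')=\int dQ\,dA\ \varpi(Q,A)\ \E_s\!\int d\theta\;\cO'\,e^{\frac12\tr\cQ\theta^t\theta},\qquad
\cQ=\begin{pmatrix}Q&W+\ii\sqrt\tau A\\-(W+\ii\sqrt\tau A)^t&Q^\dagger\end{pmatrix}.
\]
The shift multiplies the Gaussian density by $\exp(-\ii N\sqrt\tau\tr AW^t+\frac{N\tau}2\tr W^2)$. Expanding $\|\cQ\|^2$, we find
\[
|\varpi|\le N^C\exp\Big(-N\Big[\frac{\|\cQ\|^2}4-\frac m2+\frac{1-\tau}2\|A\|^2\Big]\Big).
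\]
The Berezin integral now factorises over sites. A site contributes $\pm\Pf\cQ$ if it carries no monomial, and at most $C(1+\|\cQ\|)^m$ otherwise.

Let $\varsigma_1,\dots,\varsigma_{2m}$ be the singular values of $\cQ$, and put $d(\cQ)^2=\sum_l(\varsigma_l-1)^2$. The inequality $\varsigma e^{(1-\varsigma^2)/2}\le e^{-(\varsigma-1)^2/2}$ gives, for small $c_1,c>0$,
\[
\max\big(|\Pf\cQ|,\ c_1(1+\|\cQ\|)^m\big)\,e^{m/2-\|\cQ\|^2/4}\le e^{-c\,d(\cQ)^2}.
\]
Fix the constant $L$ in $\|\cdot\|_*$ large enough. Then the $(Q,A)$-integrand of $\mathcal F(\cO')$ is bounded by
\begin{equation}\label{twobounds}
N^Ce^{-cN(d(\cQ)^2+\|A\|^2)}\times
\begin{cases}\|\cO'\|_*&\text{for all }\cQ,\\ |\langle\cO'\rangle_\cQ|&\text{if }d(\cQ)\le1/2.\end{cases}
\end{equation}
Here $\langle\cdot\rangle_\cQ$ is the normalised average, which satisfies the assumptions of Subsection~\ref{sec:cluster}. In particular, $|\mathcal F(\cO')|\le N^C\|\cO'\|_*$.

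\subsubsection*{Step 3: The exponent $\Phi$}
We claim that
\begin{equation}\label{Phi}
\Phi\ge c\,\delta_0^2-C\ell^2,\qquad\delta_0:=\|H\|+\|T\|^2-\|\Lambda\|^2 .
\end{equation}
By Schur's inequality, $\|T\|\ge\|\Lambda\|$, with equality only if $T$ is normal. Also $\tr T^2=\tr\Lambda^2$. For $H=0$ we have $2b=(\|T\|^2-\tau\tr T^2)/(1-\tau^2)$, and $q(W)$ is the same expression in $\Lambda$. Therefore
\begin{equation}\label{Phi1}
\Phi\ge\tfrac12(\|T\|^2-\|\Lambda\|^2)-C\|H\|.
\end{equation}
This proves \eqref{Phi} when $d'=0$.

For $d'>0$, test the maximum defining $b$ with a block diagonal $Z$. By the preceding argument, the first block can be chosen to contribute at least $0$ to $\Phi$. For the second block, choose an orthonormal basis in which $r^{-1}\Lambda_2r$ is upper triangular. In this basis write $1+r^tr=\mathsf R^t\mathsf R$, with $\mathsf R$ upper triangular and $t_l=1/\mathsf R_{ll}\in[c,1]$. Take $Z_2=\mathsf R^{-1}\operatorname{diag}(w_l)$, where $w_l=\lambda_l/(1+\tau)$. The contribution to $\Phi$ is
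\[
\sum_l\Big[-w_l^2(1-t_l)-\frac\tau2w_l^2(1-t_l)^2-\log t_l\Big]
\ge\sum_l\Big[(1-w_l^2)(1-t_l)+\frac{1-\tau w_l^2}2(1-t_l)^2\Big].
\]
Since $|w_l|\le1+\ell$ and $\det(1+H)=\prod t_l^{-2}$, this is at least $c\|H\|^2-C\ell^2$. Combining it with \eqref{Phi1} and the boundedness of $\delta_0$ gives \eqref{Phi}. Note that $e^{CN\ell^2}=N^{CK}$.

\subsubsection*{Step 4: The supersymmetric cancellation}
Put $\delta=\delta_0+\|A\|+d(\cQ)$. Consider just two sites. Let $u,v$ be independent standard Gaussian $2\times n$ matrices, and put
\[
\Xi'=v(S^tv^t+\ii\Theta u^t)+\psi\bpsi .
\]
We claim that there is $\alpha>0$ such that, for every monomial $\mu$ of degree between $1$ and $4$ in the components of $\Xi'$,
\begin{equation}\label{susy}
|\E_{u,v}\langle\mu(\Xi')\rangle_\cQ|\le C\delta^\alpha\qquad\text{whenever }\delta\le1/2.
\end{equation}
The left-hand side and $\delta$ are continuous semialgebraic functions on the compact set of $(T,H,\Lambda,Q,A)$ with $\|T\|\le C_*$, $H\ge0$, $\delta\le1/2$, and $\Lambda$ normal with the eigenvalues of $T$. By the \L ojasiewicz inequality \cite[Cor.~2.6.7]{BCR}, it suffices to show that the left-hand side vanishes when $\delta=0$.

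In that case $H=A=0$ and $T$ is unitarily conjugate to $\Lambda$. After rotating $u$ and $v$, we may assume $S=W$. For small $\mathsf x\in\F^{2\times2}$, define the operators $\mathcal Lv=\mathsf xv-vW$ and $\mathcal Kv=v(1-WW^t)$ on $\F^{2\times n}$. Integrating over $u$ and then over $v$,
\[
\E_{u,v}\,e^{\tr\mathsf xv(W^tv^t+\ii u^t)}=\det(\mathcal L^t\mathcal L+\mathcal K)^{-1/2}.
\]
Since $\cQ^\dagger\cQ=1$, we have $Q^\dagger W=WQ^\dagger$ and $Q^\dagger Q=1-WW^t$. Writing $\mathcal R_Q$ for right multiplication by $Q$, the operator $\mathcal R_{Q^\dagger}$ commutes with $\mathcal L$, and so
\[
\langle e^{\tr\mathsf x\psi\bpsi}\rangle_\cQ^2
=\det\begin{pmatrix}\mathcal R_Q&-\mathcal L^t\\ \mathcal L&\mathcal R_{Q^\dagger}\end{pmatrix}
=\det(\mathcal L^t\mathcal L+\mathcal K).
\]
The normalisation is correct because the last determinant is $1$ at $\mathsf x=0$. Thus $\E_{u,v}\langle e^{\tr\mathsf x\Xi'}\rangle_\cQ=1$ near $\mathsf x=0$, and all nonconstant monomials have mean zero. This proves \eqref{susy}.

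\subsubsection*{Step 5: Small frequencies}
Let $\mathcal U=\{\max_i\|u_i\|\le N^{1/3}\}$. Define the entire function $I(\kappa)$ by restricting \eqref{rep} to $\mathcal U$ and replacing $R_e(s_is_j\xi_e)$ with
\[
1+f_e:=R_e(\kappa s_is_j\xi_e).
\]
We claim that
\begin{equation}\label{disc}
|I(\kappa)|\le N^{C+CK}\qquad\text{for }|\kappa|\le N^\eps .
\end{equation}

By the truncation, the derivatives of $R_e$ of each fixed order are bounded at arguments of norm at most $N^{-\eps}$. Those of order one and two at the origin (order one for loops) are $O(N^{-10})$. Moreover,
\[
\|\kappa\xi_e\|_*\le N^{-1/2+C\eps}(1+\|u_i\|+\|u_j\|).
\]
Let $J=\{i:\|u_i\|>N^\eps\}$. By Taylor's formula, the $f_e$ with $e\cap J=\emptyset$ satisfy the hypotheses of Lemma~\ref{lem:cluster} with $\rho=N^{C\eps}$, and
\begin{equation}\label{crude}
\sum_{e\cap J=\emptyset}\|f_e\|_*\le N^{1/2+C\eps},\qquad
\sum_{e\cap J\ne\emptyset}\|f_e\|_*\le\Delta(U):=N^{-1/7}\sum_{i\in J}\|u_i\|^2 .
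\end{equation}
For standard Gaussian $U$, the variable $e^{\Delta(U)}$ is bounded in every $L^p$.

Where $\delta>N^{-1/5}$, use the first bound in \eqref{twobounds}. Together with \eqref{Phi}, it supplies a factor $e^{-cN\delta^2}$, which absorbs the loss $\exp(N^{1/2+C\eps})$ from \eqref{crude}.

Where $\delta\le N^{-1/5}$, use the second bound. Apply Lemma~\ref{lem:cluster} to the edges disjoint from $J$, and include the other factors in $\cO$. Let $\mathfrak d(U)$ be the largest value of
\[
\Big|\frac1N\sum_{i\notin J}\mu(u_i,v_i)-\E\mu\Big|
\]
over monomials $\mu$ of degree at most $4$, where $\E\mu$ is the standard Gaussian mean. The sign average removes the odd Taylor terms of non-loops. Up to $O(N^{-1/2+C\eps})$, the sum $\sum_{e\cap J=\emptyset}\langle f_e\rangle_\cQ$ therefore consists of the quartic terms of non-loops and the quadratic terms of loops. These are, respectively, $\kappa^4N^{-2}$ times a symmetric double sum over sites and $\kappa^2N^{-1}$ times a single sum. Replacing empirical moments by Gaussian ones and using \eqref{susy}, we get
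\[
\Big|\sum_{e\cap J=\emptyset}\langle f_e\rangle_\cQ\Big|\le N^{C\eps}\big(\mathfrak d(U)+N^{-\alpha/5}+N^{-1/2}\big).
\]
We always have $\mathfrak d\le N^{C\eps}$. By (G1) and Hoeffding's inequality, $\mathfrak d\le N^{-1/5}$ except with Gaussian probability $e^{-\sqrt N}$. For $\eps$ small, the exponential of the right-hand side is thus bounded in every $L^p$. H\"older's inequality now gives \eqref{disc}.

\subsubsection*{Step 6: Large frequencies}
We show that the complement of $\mathcal U$ contributes $O(e^{-\sqrt N})$ to \eqref{fourier}. Fix the signs and the nonempty set $J'=\{i:\|u_i\|>N^{1/3}\}$. Let $U',V'$ be $U,V$ with the rows in $J'$ set to zero. The generating function is $e^{\sigma^2\tr\Xi\Xi^t/2}\prod_e\widetilde\varphi_e$, where $\widetilde\varphi_e$ refers to $\widetilde X$. As in Step 1, the first factor has norm at most $(N(1+\|U\|))^Ce^{-c\sigma^2\|U\|^2}$.

Consider first the edges that meet $J'$. Up to a term of norm $N^{-1/2+C\eps}$, the entry $\Xi_{ji}$ equals $\ii a_{ij}$, where $a_{ij}=v_j\Theta u_i^t/\sqrt N$. Hence
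\[
\|\widetilde\varphi_e\|_*\le1-\tfrac12\max\big(h(a_{ij}),h(a_{ji})\big)+N^{-1/2+C\eps},
\]
with the term in $h$ omitted for loops. The product over these edges is at most
\[
\prod_{i\in J'}\exp\Big(N^{1/2+C\eps}-\frac14\sum_jh(a_{ij})\Big).
\]
Use \eqref{unstructured} when $\|u_i\|\le N^{B+1}$, and the factor $e^{-c\sigma^2\|u_i\|^2}$ otherwise. Integration over $u_i$, $i\in J'$, then gives at most $\exp(-c|J'|N^{2/3})$, polynomial factors included.

For the other edges write $\widetilde\varphi_e=\gamma_e\widetilde R_e$. As in \eqref{crude}, $\|\prod\widetilde R_e\|_*\le\exp(N^{1/2+C\eps}+\Delta(U'))$. In $\prod\gamma_e$, the exponential of the cross term again has polynomial norm. The quartic Grassmann factor differs from the one in $\mathcal F$ by a factor of norm at most $e^{C|J'|}$. On real matrices, $q$ is a sum of nonnegative edge contributions. So the numerical factor, times $e^{-\tr PVT+\frac12\tr P^tHP}$, has modulus at most $e^{-Nb-\mathcal E'(U')}$, where
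\[
2\mathcal E'(U')=q(V'\Theta U'^t)/N+\tr U'\Theta H\Theta U'^t\ge0 .
\]
It remains to bound $\int e^{-\mathcal E'+\Delta}dU'$, over rows of norm at most $N^{1/3}$.
\begin{itemize}
\item If $|J'|\le N^{0.9}$, then $V'^tV'\ge N-|J'|N^{2\eps}$. The lower bound \eqref{EU} holds for $\mathcal E'$ with the loss $|J'|N^{2\eps-1}\|U'\|^2$. By H\"older's inequality, the integral is at most $\exp(C|J'|N^{2\eps})$.
\item If $|J'|>N^{0.9}$, use $\mathcal E'\ge0$, $\Delta\le N^{5/3-1/7}$ and the volume bound $e^{CN\log N}$. The integral is at most $\exp(|J'|N^{0.63})$.
\end{itemize}
By \eqref{twobounds} and \eqref{Phi}, the set $J'$ contributes at most $\exp(-c|J'|N^{2/3})$, with a smaller $c$. Summing over $J'$ gives $I_{\widehat X}=I(1)+O(e^{-\sqrt N})$.

\subsubsection*{Step 7: Conclusion}
The first bound of the proposition now follows from \eqref{disc}. By Cauchy's estimate, $I(1)$ differs from the sum of its Taylor coefficients of order at most $M$ by at most $N^{C+CK-\eps M}$.

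The $p$-th coefficient is \eqref{rep}, restricted to $\mathcal U$, with $\prod_eR_e$ replaced by its part of degree $p$. That part has norm at most $(N(1+\|U\|))^{C_p}$. By \eqref{twobounds} and H\"older's inequality, the restriction to $\mathcal U$ can be removed at a cost $O(e^{-\sqrt N})$. By \eqref{chaos} and Fourier inversion, the resulting integrals add up to $I_M$. \qed

\subsection{Proof of Theorem~\ref{thm:moments}}

Cutting off a polynomial test function at radius $N$ changes both terms of \eqref{main} by less than any power of $N$, and gives it polynomial norm. So Theorem~\ref{thm:main} applies to each statistic $\mathsf S$ in question. By Lemma~\ref{lem:weight}, it suffices to show that $\E[\mathsf S(G)\mathsf P(G)]$ has a complete expansion in powers of $N^{-1/2}$ for each fixed product $\mathsf P$ of traces. We identify the leading terms at the end.

\subsubsection*{The complex and symplectic classes}
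In the Schur decomposition of $G$, the strictly upper triangular entries are independent Gaussians, independent of the exchangeable eigenvalues. Expand $\mathsf P$ in indices and integrate out these entries. This expresses $\E[\mathsf S\mathsf P]$ through finitely many joint moments of polynomial linear statistics of the unscaled eigenvalues. We show that such moments are polynomials in $N$, by a factorisation of Wiener--Hopf type.

After a constant rescaling, the eigenvalues $\zeta_1,\dots,\zeta_N$ (one from each conjugate pair if $\F=\HH$) form the planar ensemble with weight $\exp(-\frac{|\zeta|^2-\tau\re\zeta^2}{1-\tau^2})$. Its orthogonal polynomials are the $p_l$, with squared norms proportional to $l!$; see \cite{ABO}. The operators $\mathsf ap_l=lp_{l-1}$ and $\mathsf a^tp_l=p_{l+1}$ are transposes of each other in the orthonormal basis. Let $\mathcal W$ be the algebra they generate, and let $\mathcal W_+$ be the span of $(\mathsf a^t)^i\mathsf a^l$ with $i\ge l$.

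The compression $\mathsf T_f$ of multiplication by $f=\zeta^{p_1}\bar\zeta^{p_2}$ to holomorphic polynomials is $(\mathsf a+\tau\mathsf a^t)^{p_2}(\mathsf a^t+\tau\mathsf a)^{p_1}\in\mathcal W$. Let $f=\prod_i(1+t_if_i)$, with polynomials $f_i$ and commuting variables satisfying $t_i^2=0$. For $\F=\HH$ we may assume $f_i(\bar\zeta)=f_i(\zeta)$. Write $[\cdot]_N$ for the restriction to degrees below $N$. The formulas of Andr\'eief and de Bruijn give
\[
\E\prod_jf(\zeta_j)=\det[\mathsf T_f]_N\quad(\F=\C),\qquad
\E\prod_jf(\zeta_j)=\frac{\Pf[\mathsf T_{(\zeta-\bar\zeta)f}]_{2N}}{\Pf[\mathsf T_{\zeta-\bar\zeta}]_{2N}}\quad(\F=\HH).
\]
We claim that
\[
\mathsf T_f=E_1E_2^t,\qquad\mathsf T_{(\zeta-\bar\zeta)f}=E_3\,\mathsf T_{\zeta-\bar\zeta}\,E_3^t
\]
respectively, where each $E_i-1$ is a polynomial in the $t$'s, without constant term and with coefficients in $\mathcal W_+$.

Both factorisations follow by induction on the degree in $t$. The first uses $\mathcal W=\mathcal W_++\mathcal W_+^t$. For the second, $\mathsf T_{\zeta-\bar\zeta}=(1-\tau)(\mathsf a^t-\mathsf a)$, and we need every antisymmetric element of $\mathcal W$ to have the form $E(\mathsf a^t-\mathsf a)+(\mathsf a^t-\mathsf a)E^t$ with $E\in\mathcal W_+$. Its top degree symbol is an antisymmetric polynomial in two variables. This is their difference times a symmetric polynomial, which is the symbol of some $E+E^t$. Induction on the degree proves the claim.

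The $E_i$ are triangular, and their $l$-th diagonal entries are polynomials in $l$. Hence $\log\E\prod_jf(\zeta_j)$ is the sum of a fixed polynomial over $l<N'$, and is a polynomial in $N$.

\subsubsection*{The real class}
Each statistic is a trace of a power of the matrix plus a sum, over conjugate pairs of non-real eigenvalues, of a symmetric polynomial in the pair. Only this sum needs attention.

Apply \eqref{KR} with $d=2$, and put $\nu=N-2$. The volume of the Grassmannian is a constant times $(2\pi)^N/\nu!$. Write the unscaled $2\times2$ block as
\[
T=\begin{pmatrix}\mathsf x+b_1&b_2+a\\ b_2-a&\mathsf x-b_1\end{pmatrix}.
\]
Its eigenvalues are $\mathsf x\pm\ii\mathsf y$, where $\mathsf y^2=a^2-|b|^2$. We must expand
\begin{equation}\label{realint}
\frac1{\nu!}\int_{a^2>|b|^2}f(T)\,e^{-\frac{\mathsf x^2+|b|^2}{1+\tau}-\frac{a^2}{1-\tau}}\,
\E\Big[\det(Y\mapsto G_\nu Y-YT)\ \mathsf P\begin{pmatrix}T&g\\0&G_\nu\end{pmatrix}\Big]\,dT,
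\end{equation}
where $f$ is a polynomial and $g$ has independent Gaussian entries of variance $1-\tau^2$.

Write the determinant as a Berezin integral with $\Xi=\psi\bpsi$. The factor $e^{\tr G_\nu\Xi}$ shifts $G_\nu$ by $\Xi^t+\tau\Xi$. By Wick's formula, $\mathsf P$ then becomes a polynomial in $\nu$, $T$ and traces of words in $\Xi,\Xi^t$. Each such trace contains the antisymmetric $2\times2$ matrices $\psi^t\psi$ and $\bpsi\bpsi^t$ equally often. It is thus a polynomial in the entries of $\bpsi\psi$ and in $\tr\Xi\Xi^t$.

These insertions are produced by differentiating in $T$, and in the coefficient $\upsilon$ of $\tr\Xi\Xi^t$ in $q$ at $\upsilon=1$. By scaling, \eqref{mehler} holds for general $\upsilon$ with $1-t$ replaced by $1-\upsilon t$. Hence \eqref{realint} is a finite sum of polynomials in $\nu$ times the coefficient of $t^\nu$ in functions
\begin{equation}\label{genf}
\frac{\phi(t)}{(1-t)^l}\int_{a^2>|b|^2}\tilde f(T)\,e^{-k_1\mathsf x^2-k_2\mathsf y^2-k_3|b|^2}\,dT .
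\end{equation}
Here $\phi$ is analytic for $|t|<1/\tau$, $\tilde f$ is a polynomial, and
\[
k_1=\frac1{1+\tau}-\frac t{1+\tau t},\qquad k_2=\frac1{1-\tau}-\frac t{1-\tau t},\qquad k_3=\frac2{1-\tau^2}.
\]
For $\tilde f=1$, the integral is a constant multiple of
\[
\frac1{\sqrt{k_1}\sqrt{k_2}\sqrt{k_3}\,(\sqrt{k_2}+\sqrt{k_3})}.
\]
A general $\tilde f$ may be averaged over the signs of $\mathsf x,a$ and rotations of $b$. It is then obtained by differentiating in $k_1,k_2,k_3$.

The functions $k_1,k_2$ have positive real part on $\{|t|\le1,\ t\ne1\}$ and simple zeros at $t=1$. So \eqref{genf} continues analytically to a disc of radius greater than $1$, slit along $[1,\infty)$. At $t=1$ it is meromorphic in $(1-t)^{1/2}$. By singularity analysis \cite[Ch.~VI]{FS}, its coefficients have complete expansions in powers of $\nu^{-1/2}$.

\subsubsection*{Leading terms}
Since $\E\overline L_M=1$, Theorem~\ref{thm:main} gives
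\[
|\E\mathsf S(X)-\E\mathsf S(G)|\le C\,(\operatorname{Var}\mathsf S(G))^{1/2}+o(1).
\]
For the mixed moments, $\mathsf S(G)/N\to c_0$ in $L^2$, by the elliptic law for $G$ and the Gaussian tail of its operator norm. This proves (i). For even $N$, the number of real eigenvalues of $G$ has mean asymptotic to $\sqrt{2(1+\tau)N/(\pi(1-\tau))}$ and variance $O(\sqrt N)$ \cite{FN07,FN08,BMS}. This identifies the leading term in (ii), since the expansion holds along all $N$. \qed

\end{document}
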